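\documentclass[11pt,tbtags]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\title[The sharp regularity of the convection term]{The sharp regularity of the convection term for uniqueness in degenerate parabolic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in dimension $N\ge2$ nonnegative solutions of
$\partial_tu-\Delta u^m+\dv(uE)=0$ are unique for every drift $E$ of class
$C^\alpha$ if and only if $\alpha\ge1-2/m$. Uniqueness is proved for
renormalized solutions with $L^1$ data and Leray--Lions operators. Below the
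threshold it fails for a gradient drift and, if $N\ge3$, for a drift
independent of time.
\end{abstract}

\maketitle

\section{Introduction}

We study the uniqueness of nonnegative solutions to
\begin{equation}\label{P}
\left\{
\begin{aligned}
&\frac{\partial u}{\partial t}-\dv\big(a(x,t,u,\nabla u^m)\big)+\dv(uE)=f
&&\text{in }Q_T=\R^N\times(0,T),\\
&u(x,0)=u_0(x)&&\text{in }\R^N.
\end{aligned}\right.
\end{equation}
Here $m>0$, the function $a$ defines a Leray--Lions operator of growth $p>1$,
$E=E(x,t)$ is a given vector field, and $f$, $u_0$ are nonnegative and
integrable. The main example is the porous medium equation with drift,
\begin{equation}\label{PME}
\frac{\partial u}{\partial t}-\Delta u^m+\dv(uE)=0,\qquad m>1.
\end{equation}

The difficulty is that the diffusion vanishes with $u$ faster than the
convection does. At positive densities the equation is parabolic, and the
regularity of $E$ should be irrelevant. Near the vacuum it resembles the
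continuity equation, for which uniqueness needs about one derivative of $E$
(see \cite{DL} and the counterexamples in \cite{Aiz,Dep,BCK}).

For uniformly parabolic problems the question is well understood. Blanchard,
Murat and Redwane \cite{BMR} proved that renormalized solutions with $L^1$ data
are unique when the convection term $\dv K(u)$ is locally Lipschitz in $u$.
Di Nardo, Feo and Guib\'e \cite{DFG} allowed $K=K(x,t,u)$ to be merely
measurable in $(x,t)$. Thus no smoothness of the drift is needed when $m=1$.

For degenerate problems, uniqueness is known when the convection does not
depend on $x$ \cite{Otto,CW}, or when it is controlled by the diffusion
\cite{BR,FG}. For \eqref{PME} the square root condition of \cite{Otto,FG}
corresponds to $m\le2$. For larger $m$, the results known to us assume that $E$
is smooth or has a full derivative in a Sobolev sense \cite{BH,KR,Ig,HKK}. On
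the other hand, existence and H\"older continuity of solutions need only
integrability of $E$ \cite{KZ,HKK}. To our knowledge it was not known whether
uniqueness holds for bounded drifts when $m>2$, nor for any H\"older class.

We find the exact threshold. For $N\ge2$, bounded weak solutions of \eqref{PME}
are unique for all drifts of class $C^\alpha$ in $x$ if and only if
\begin{equation}\label{threshold}
\alpha\ge1-\frac2m ,
\end{equation}
while for $N=1$ every bounded drift gives uniqueness (Theorem \ref{th4}). The
threshold moves from the parabolic value $0$ at $m=2$ to the hyperbolic value
$1$ as $m\to\infty$. The positive part (Theorem \ref{th1}) holds for
Problem \eqref{P}, with $1-p'/m$ in place of $1-2/m$, and includes the critical
exponent. Below the threshold we construct two continuous solutions which start
from the same datum and later have disjoint supports (Theorem \ref{th2}). For
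\eqref{PME} the drift in this example is a gradient. If $N\ge3$, uniqueness
also fails for a drift independent of time (Theorem \ref{th3}).

Both parts depend on whether mass can pass through the level $u=0$. For
uniqueness we follow the scheme of \cite{BMR,DFG}, in which the solutions are
compared between two levels and the flux through these levels is shown to
vanish. Such a localization away from $u=0$ is also used in \cite{FG}. The new
estimate is Lemma \ref{lem1}, where $E$ is regularized at a scale tied to the
level, in the spirit of \cite{CET}. The counterexample is a self-similar flow,
like those of \cite{Aiz,Dep}, and its pieces are staggered in time, as in
\cite{BCK}. Here the staggering serves to dilute the mass, so much that the
pressure gradient is H\"older continuous and can be absorbed into the drift.

Section 2 contains the hypotheses and the notions of solution. The theorems are
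stated in Section 3 and proved in Section 4.

\section{Assumptions and Definitions}

Let $N\ge1$, $T>0$, $p>1$, $p'=p/(p-1)$ and $m>0$. The subscript ``loc'' refers
to the space variable only. We make the following assumptions.

\begin{itemize}
\item $a:Q_T\times[0,\infty)\times\R^N\to\R^N$ is a Carath\'eodory function.
There is $\alpha_0>0$ such that, almost everywhere in $Q_T$ and for all
$s,\xi,\bar\xi$,
\begin{equation}\label{coer}
a(x,t,s,\xi)\cdot\xi\ge\alpha_0|\xi|^p,\qquad
\big(a(x,t,s,\xi)-a(x,t,s,\bar\xi)\big)\cdot(\xi-\bar\xi)\ge0 .
\end{equation}
For each $k>0$ there are $L_k\in L^{p'}_{\loc}(Q_T)$ and $\beta_k>0$ such that,
for $0\le s,\bar s\le k$,
\begin{equation}\label{lip}
\begin{gathered}
|a(x,t,s,\xi)|\le L_k+\beta_k|\xi|^{p-1},\\
|a(x,t,s,\xi)-a(x,t,\bar s,\xi)|\le\big(L_k+\beta_k|\xi|^{p-1}\big)|s-\bar s| .
\end{gathered}
\end{equation}
\item The data satisfy
\begin{equation}\label{data}
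E\in\big(L^{p'}_{\loc}(Q_T)\big)^N,\qquad 0\le f\in L^1(Q_T),\qquad
0\le u_0\in L^1(\R^N).
\end{equation}
\end{itemize}

We write $T_k(s)=\max(-k,\min(k,s))$ and
\[
F_u=a(x,t,u,\nabla u^m)-uE .
\]
As usual, $\nabla u^m$ is defined through the truncations $T_k(u^m)$. On
$\{u>0\}$ we put $\nabla u=\nabla u^m/(mu^{m-1})$.

\begin{definition}
A function $u\ge0$ is a \emph{renormalized solution} of \eqref{P} if
$u\in C([0,T];L^1_{\loc}(\R^N))$, $u(0)=u_0$, $F_u\in(L^1_{\loc}(Q_T))^N$,
\[
T_k(u^m)\in L^p(0,T;W^{1,p}_{\loc}(\R^N))\quad\text{for all }k>0,
\]
\begin{equation}\label{infty}
\lim_{n\to\infty}\frac1n\int_{\{n<u<2n\}\cap\{|x|<R\}}|F_u\cdot\nabla u|\,dxdt=0
\quad\text{for all }R>0,
\end{equation}
and
\begin{equation}\label{ren}
\frac{\partial S(u)}{\partial t}-\dv\big(S'(u)F_u\big)+S''(u)F_u\cdot\nabla u=fS'(u)
\quad\text{in }\mathcal D'(Q_T)
\end{equation}
for every $S\in C^2([0,\infty))$ such that $S'$ has compact support in
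$[0,\infty)$ and $S''$ vanishes near $0$.
\end{definition}

\begin{definition}
A function $u\ge0$ is a \emph{bounded weak solution} of \eqref{P} if
$u\in L^\infty(Q_T)\cap C([0,T];L^1(\R^N))$, $u(0)=u_0$,
$u^m\in L^p(0,T;W^{1,p}_{\loc}(\R^N))$, and the equation holds in
$\mathcal D'(Q_T)$.
\end{definition}

Every bounded weak solution is a renormalized solution. This follows from the
classical chain rule for $\langle\partial_tu,\varphi\,h(u^m)\rangle$ with $h$
Lipschitz (see \cite{AL,CW}).

The regularity that we require of the drift is the following.

\begin{itemize}
\item[(D)] Along some sequence $\delta\to0^+$ there are decompositions
$E=E_\delta+R_\delta$ in $(L^{p'}_{\loc}(Q_T))^N$, with
$\dv E_\delta\in L^1_{\loc}(Q_T)$, such that the sequences
\[
\delta\dv E_\delta\qquad\text{and}\qquad\delta^{p'-m}|R_\delta|^{p'}
\]
are bounded in $L^1$ and equi-integrable on every bounded subset of $Q_T$.
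\end{itemize}

\begin{remark}\label{remD}
Under \eqref{data}, condition (D) holds in each of the following cases:
\begin{enumerate}
\item[(i)] $m\le p'$;
\item[(ii)] $\dv E\in L^1_{\loc}(Q_T)$;
\item[(iii)] $m>p'$ and $E\in L^{p'}(0,T;C^\alpha(\R^N))$ with $\alpha=1-p'/m$;
\item[(iv)] $m>p'$ and $E\in L^{p'}(0,T;W^{\alpha,p'}(\R^N))$ with
$\alpha=1-p'/m$.
\end{enumerate}
Take $E_\delta=0$ in case (i) and $R_\delta=0$ in case (ii). In the other two
cases let $E_\delta$ be the mollification of $E$ in $x$ at scale
$\ell=\delta^{m/p'}$, so that
\[
\delta\ell^{\alpha-1}=1\qquad\text{and}\qquad\delta^{p'-m}\ell^{\alpha p'}=1 .
\]
In case (iii) the two sequences are then dominated by $C\|E(t)\|_{C^\alpha}$ and
$C\|E(t)\|_{C^\alpha}^{p'}$. In case (iv) they tend to $0$ in $L^1_{\loc}$,
because $\|\nabla E_\delta\|_{L^{p'}}=o(\ell^{\alpha-1})$ and
$\|R_\delta\|_{L^{p'}}=o(\ell^\alpha)$.
\end{remark}

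{\slshape Notation.} The space $C^\alpha$ consists of bounded, uniformly
$\alpha$-H\"older functions, and $C^0$ stands for $L^\infty$. We denote by
$\chi_A$ the indicator function of $A$. Integrals with no domain indicated are
over $Q_T$. We fix a smooth nondecreasing $\theta$ with $\theta=0$ on
$(-\infty,1]$ and $\theta=1$ on $[2,\infty)$, and set $h_r(s)=\theta(s/r)$ for
$r>0$.

\section{Statement of the results}

\subsection{First case: uniqueness}

\begin{theorem}\label{th1}
Assume \eqref{coer}--\eqref{data} and {\rm(D)}. Let $u$ and $v$ be renormalized
solutions of \eqref{P} with data $(f,u_0)$ and $(g,v_0)$, both satisfying
\eqref{data}. Then
\begin{equation}\label{kato}
\frac{\partial}{\partial t}(u-v)^+-\dv\big(\chi_{\{u>v\}}(F_u-F_v)\big)
\le\chi_{\{u>v\}}(f-g)\quad\text{in }\mathcal D'(Q_T).
\end{equation}
If $F_u$ and $F_v$ are integrable on $Q_T$, then for every $t\in[0,T]$
\begin{equation}\label{contr}
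\int_{\R^N}(u-v)^+(t)\,dx\le\int_{\R^N}(u_0-v_0)^+dx+\int_0^t\!\!\int_{\R^N}(f-g)^+dxds .
\end{equation}
In particular, \eqref{P} has at most one renormalized solution with integrable
flux.
\end{theorem}

\subsection{Second case: nonuniqueness}

Consider the model equation
\begin{equation}\label{model}
\frac{\partial u}{\partial t}-\dv\big(|\nabla u^m|^{p-2}\nabla u^m\big)+\dv(uE)=0 .
\end{equation}

\begin{theorem}\label{th2}
Let $N\ge2$, $m>p'$ and $0<\alpha<1-p'/m$. If $p<2$, assume also
$\alpha\le p-1$. There are compactly supported $E\in C^\alpha(\R^N\times[0,T])$
and $0\le u_0\in C^{1,1}(\R^N)$ for which \eqref{model} has two bounded weak
solutions $u_1\neq u_2$ with initial datum $u_0$. Both are continuous and
compactly supported, the gradients $\nabla u_i^m$ are continuous, and $u_1(T)$
and $u_2(T)$ have disjoint supports. If $p=2$, then $E=\nabla\Phi$ for a
compactly supported potential $\Phi$.
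\end{theorem}

\begin{theorem}\label{th3}
Let $N\ge3$, $m>2$ and $0<\alpha<1-2/m$. There are a time-independent drift
$E\in C^\alpha(\R^N)$ and a continuous $u_0\ge0$, both compactly supported,
such that for every $T>0$ equation \eqref{PME} has two different bounded weak
solutions in $Q_T$ with initial datum $u_0$.
\end{theorem}

\subsection{The porous medium equation}

\begin{theorem}\label{th4}
Let $m>1$ and $0\le\alpha<1$. The following statements are equivalent.
\begin{enumerate}
\item[(a)] For every $E\in L^\infty(0,T;C^\alpha(\R^N))$ and every initial
datum, \eqref{PME} has at most one bounded weak solution.
\item[(b)] Either $N=1$ or $\alpha\ge1-2/m$.
\end{enumerate}
\end{theorem}

\begin{remark}
The energy bound $\nabla u^m\in L^2$ gives $u$ a fractional derivative of order
$\beta=1/m$. Condition \eqref{threshold} reads $\alpha+2\beta\ge1$, which is the
form of the Onsager condition of \cite{CET}. By Remark \ref{remD}(iv) and
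Theorem \ref{th2}, the threshold is the same for drifts in
$L^2(0,T;H^\alpha(\R^N))$.
\end{remark}

\begin{remark}
The solutions in Theorems \ref{th2} and \ref{th3} have compact support. They
therefore also solve the Dirichlet and the no-flux problem in any domain that
contains this support. Normalize their mass to $1$ and take $p=2$. By the
superposition principle \cite{Tre}, they are the marginal densities of two weak
solutions of the McKean--Vlasov equation
\[
dX_t=E(X_t,t)\,dt+\sqrt2\,u(X_t,t)^{(m-1)/2}\,dB_t
\]
with the same initial law. Uniqueness in law thus fails for this equation as
well.
\end{remark}

\begin{remark}
Theorem \ref{th1} uses the sign of the solutions, and it does not treat
Dirichlet boundaries. We also leave open time-independent drifts in dimension
$2$, and the range $p-1<\alpha<1-p'/m$ when $p<2$.
\end{remark}

\section{Proof of the results}

We begin with the lemma showing that, under (D), no mass crosses the level
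$u=0$. For a renormalized solution $u$ put
\[
e_\delta(u)=h_\delta'(u)\,a(x,t,u,\nabla u^m)\cdot\nabla u\ge0,\qquad
G_\delta(s)=\int_0^sr\,h_\delta'(r)\,dr=\delta\,G_1(s/\delta).
\]
Then
\begin{equation}\label{split}
h_\delta'(u)F_u\cdot\nabla u=e_\delta(u)-E\cdot\nabla G_\delta(u).
\end{equation}

\begin{lemma}\label{lem1}
Let $u$ and $v$ be as in Theorem \ref{th1}, and let
$0\le\varphi\in C_c^\infty(Q_T)$. Along the sequence in {\rm(D)},
\[
\int\varphi\,e_\delta(u)\to0,\qquad
\int\varphi\,E\cdot\nabla\big(G_\delta(u)-G_\delta(v)\big)^+\to0 .
\]
Moreover $f=0$ almost everywhere on $\{u=0\}$.
\end{lemma}

\begin{proof}
Let $\Theta_\delta$ be either $G_\delta(u)$ or $(G_\delta(u)-G_\delta(v))^+$.
It belongs to $L^p(0,T;W^{1,p}_{\loc})$. The functions $\Theta_\delta/\delta$
are uniformly bounded and converge almost everywhere, since
$G_1(u/\delta)\to G_1(2)\chi_{\{u>0\}}$.

By (D), $|\delta R_\delta|^{p'}=O(\delta^m)$ in $L^1_{\loc}$. Hence
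$\delta E_\delta\to0$ in $L^1_{\loc}$, and $\delta\dv E_\delta\to0$ in the sense
of distributions. By equi-integrability, $\delta\dv E_\delta\to0$ weakly in
$L^1_{\loc}$. Egorov's theorem now gives
\begin{equation}\label{smooth}
\int\varphi\,E_\delta\cdot\nabla\Theta_\delta
=-\int\frac{\Theta_\delta}{\delta}\,
\big(\varphi\,\delta\dv E_\delta+\delta E_\delta\cdot\nabla\varphi\big)\longrightarrow0 .
\end{equation}
For the remainder, Young's inequality and \eqref{coer} give
\begin{equation}\label{rough}
\begin{split}
|R_\delta|\,|\nabla G_\delta(u)|
&\le\frac{h_\delta'(u)}{mu^{m-1}}
\Big(\frac{\alpha_0}2|\nabla u^m|^p+Cu^{p'}|R_\delta|^{p'}\Big)\\
&\le\frac12e_\delta(u)+C\delta^{p'-m}|R_\delta|^{p'}\chi_{\{\delta<u<2\delta\}} .
\end{split}
\end{equation}
The last term tends to $0$ in $L^1_{\loc}$, by equi-integrability and because
$\chi_{\{\delta<u<2\delta\}}\to0$ pointwise.

Now take $S(0)=0$ and $S'=1-h_\delta$ in \eqref{ren}, and test with $\varphi$.
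We have $0\le S\le2\delta$. Also $F_u=0$ almost everywhere on $\{u=0\}$,
because \eqref{coer} and continuity force $a(x,t,0,0)=0$. So the terms
containing derivatives of $\varphi$ tend to $0$, and \eqref{split} yields
\[
\int\varphi\,e_\delta(u)+\int\varphi f\,\big(1-h_\delta(u)\big)
=\int\varphi\,E\cdot\nabla G_\delta(u)+o(1).
\]
By \eqref{smooth} and \eqref{rough}, the right-hand side is at most
$\frac12\int\varphi\,e_\delta(u)+o(1)$. Since $f\ge0$, both integrals on the
left tend to $0$. This proves the first and the last assertion, and they hold
for $v$ too. The second assertion follows from \eqref{smooth}, from
\eqref{rough} for $u$ and for $v$, and from the bound
$|\nabla\Theta_\delta|\le|\nabla G_\delta(u)|+|\nabla G_\delta(v)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
In Step 1 we compare the solutions on a compact range of positive levels. In
Step 2 we remove the upper cut-off by \eqref{infty} and the lower one by
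Lemma \ref{lem1}. We fix $0\le\varphi\in C_c^\infty(Q_T)$.

\medskip
{\slshape Step 1.} Let $0\le h\in C^1_c((0,\infty))$, $S(s)=\int_0^sh$ and
$Z=S(u)-S(v)$. We claim that
\begin{multline}\label{step1}
-\int Z^+\partial_t\varphi
+\int_{\{u>v\}}\big(h(u)F_u-h(v)F_v\big)\cdot\nabla\varphi\\
\le\int_{\{u>v\}}\varphi\big(fh(u)-gh(v)-h'(u)F_u\cdot\nabla u+h'(v)F_v\cdot\nabla v\big).
\end{multline}
The function $Z$ is bounded and lies in $L^p(0,T;W^{1,p}_{\loc})$. By
\eqref{ren}, $\partial_tZ$ is the sum of a function in $L^1_{\loc}$ and the
divergence of a field in $L^{p'}_{\loc}$. After mollification in time, we may
therefore test the equation for $Z$ with $\varphi\,h_\eps(Z)$.

As $\eps\to0$ we have $h_\eps(Z)\to\chi_{\{Z>0\}}$. Clearly
$\{Z>0\}\subset\{u>v\}$. On $\{u>v,\ Z=0\}$ both $h$ and $h'$ vanish at $u$ and
at $v$, because $h\ge0$. Thus \eqref{step1} follows once we show that
\begin{equation}\label{diss}
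\liminf_{\eps\to0}\int\varphi\,h_\eps'(Z)\,I\ge0,\qquad
I=\big(h(u)F_u-h(v)F_v\big)\cdot\nabla Z .
\end{equation}

Put $\mu=\min(h(u),h(v))$. We have
\begin{equation}\label{elem}
|h(u)^2-h(v)^2|\le C|Z|,\qquad\mu^2|u-v|\le C|Z| .
\end{equation}
The first bound holds because $|(h^2)'|\le Ch$. For the second, note that
$h\ge\mu/2$ on an interval between $u$ and $v$ of length $\min(|u-v|,c\mu)$,
and that $\mu$ and $|u-v|$ are bounded where $\mu>0$.

Let $\Lambda$ denote nonnegative functions in $L^1_{\loc}(Q_T)$ that do not
depend on $\eps$. Each of $h(u)^2$, $h(u)h(v)$ and $h(v)^2$ differs from $\mu^2$
by at most $|h(u)^2-h(v)^2|$. Expanding $I$, we get
\[
I\ge\mu^2(F_u-F_v)\cdot(\nabla u-\nabla v)-\Lambda|Z| .
\]
Where $\mu>0$, both $u$ and $v$ lie in the support of $h$, on which
$b(s)=s^{1-m}/m$ is Lipschitz. There
\[
\nabla u-\nabla v=b(u)(\nabla u^m-\nabla v^m)+\big(b(u)-b(v)\big)\nabla v^m ,
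\]
so \eqref{coer}--\eqref{data} give
$(F_u-F_v)\cdot(\nabla u-\nabla v)\ge-\Lambda|u-v|$. By \eqref{elem} we
conclude that $I\ge-\Lambda|Z|$. Since
$h_\eps'(Z)|Z|\le C\chi_{\{\eps<Z<2\eps\}}$, dominated convergence proves
\eqref{diss}.

\medskip
{\slshape Step 2.} Take $h=h_\delta(1-h_n)$ in \eqref{step1} and let
$n\to\infty$. By \eqref{infty}, inequality \eqref{step1} holds with
$h=h_\delta$. By \eqref{split}, the two terms containing $h'$ are then at most
\[
\int\varphi\,e_\delta(v)+\int\varphi\,E\cdot\nabla\big(G_\delta(u)-G_\delta(v)\big)^+ .
\]
This tends to $0$ by Lemma \ref{lem1}. The same lemma gives
$fh_\delta(u)\to f$ and $gh_\delta(v)\to g$ in $L^1$. Moreover
$h_\delta(u)F_u\to F_u$, $h_\delta(v)F_v\to F_v$ and $Z\to u-v$ in
$L^1_{\loc}$. This proves \eqref{kato}.

To obtain \eqref{contr}, test \eqref{kato} with $\zeta(x/R)$, where
$0\le\zeta\in C^\infty_c(\R^N)$ equals $1$ near $0$. Integrate in time and let
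$R\to\infty$.
\end{proof}

The counterexamples are assembled from moving bumps. Let
\[
\psi(y)=\tfrac{15}{16}\big((1-y^2)^+\big)^2,\qquad
\phi(x)=\psi(x_1)\cdots\psi(x_N),\qquad\mathcal C=(-1,1)^N .
\]
A \emph{drop} of mass $\mu$, centre $z$ and radius $r$ is the function
$\mu r^{-N}\phi((x-z)/r)$. A \emph{configuration} is a finite family of drops
with pairwise disjoint supports in $\mathcal C$, each carrying a colour $0$,
$1$ or $2$. We consider three operations on configurations:
\begin{itemize}
\item changing the centres and radii;
\item replacing a drop by two drops of the same colour and half the mass;
\item the inverse of the previous operation.
\end{itemize}

\begin{lemma}\label{lem2}
Let $N\ge2$ and $0<\alpha<1$. Suppose that two configurations are related by
finitely many of these operations, and let $t'<t''$. Then there are nonnegative
$W^0,W^1,W^2\in C^{1,1}(\R^N\times[t',t''])$ with pairwise disjoint compact
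supports in $\mathcal C\times[t',t'']$, and a continuous function $\Psi$ with
compact support in $\mathcal C\times(t',t'')$, such that $\nabla\Psi$ is of
class $C^\alpha$ in $(x,t)$ and
\begin{equation}\label{cont}
\partial_tW^i+\dv(W^i\nabla\Psi)=0,\qquad i=0,1,2 .
\end{equation}
Near $t'$ (resp.\ $t''$), $W^i$ is the sum of the drops of colour $i$ in the
first (resp.\ second) configuration.
\end{lemma}

\begin{proof}
It suffices to realize each operation, with everything at rest near the ends of
its time interval.

A drop with smoothly varying centre $z(t)$ and radius $r(t)$ solves
\eqref{cont} with potential $z'\cdot x+\frac{r'}{2r}|x-z|^2$. We multiply this
potential by a cut-off which equals $1$ near the drop and vanishes near the
others. To change all centres and radii, we first make the radii very small. We
then move the centres one at a time, through auxiliary positions if necessary,
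and finally set the radii to their new values. The moves are possible because
$\mathcal C$ minus a finite set is connected.

To split a drop, we first shrink it so that the concentric cube four times as
large lies in $\mathcal C$ and meets no other drop. After scaling we may assume
that the drop is $\phi$. Put $\gamma=\max(\alpha,\frac12)$. Let $c(t)$ be
smooth, nondecreasing from $0$ to $2$, constant near the ends of the time
interval, and such that
\begin{equation}\label{slow}
|c'|+|c''|\le C\big(c\,|1-c|\big)^{\gamma}.
\end{equation}
For this it is enough that $c$ leave the value $0$, and cross the value $1$,
like $e^{-1/|t-t_0|}$. Set
\[
W=\tfrac12\big(\psi(x_1-c)+\psi(x_1+c)\big)\psi(x_2)\cdots\psi(x_N).
\]
Then $\partial_tW+\partial_{x_1}(W\,c'g_c(x_1))=0$ whenever
\[
\psi(y-c)-\psi(y+c)=g_c(y)\big(\psi(y-c)+\psi(y+c)\big).
\]
For $c>1$ we take $g_c(y)=T_1(y/(c-1))$. For $0<c<1$ we take $g_c$ odd, with
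$g_c(y)=1$ for $y\ge1-c$, and for $0\le y<1-c$
\[
g_c=\frac{1-q^2}{1+q^2},\qquad q=1-\frac{4cy}{d}\in[0,1],\qquad
d=1-(y-c)^2\ge2c(1-c).
\]
Since $4cy/d\le1$, the first derivatives of $q$ in $(y,c)$ are bounded by
$C/d$. In both cases, therefore,
\[
|g_c|\le1,\qquad|\partial_yg_c|+|\partial_cg_c|\le\frac{C}{c\,|1-c|}.
\]
By \eqref{slow}, the function $c'g_c(y)$, defined as $0$ when $c\in\{0,1\}$, is
Lipschitz in $t$ and uniformly $C^\alpha$ in $y$. We take for $\Psi$ the
function $c'\int_0^{x_1}g_c$, multiplied by a cut-off supported in $(-4,4)^N$
and equal to $1$ on $[-3,3]^N$. At $c=2$ we have two drops of half the mass
with disjoint supports.

To merge two drops, we bring them to this final position and reverse time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
In Step 1 we build a pattern in a space-time box. A drop of colour $0$ enters
the box and is distributed among many smaller boxes. From each of them emerge
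a drop of colour $1$ and a drop of colour $2$, and these are collected
separately. In Step 2 we repeat the pattern inside the smaller boxes and define
the drift. In Step 3 we check that the mass may leave with either colour.

We may assume $T=1$. Indeed, if $u$ solves \eqref{model} on $(0,1)$, then
$cu(x,t/T)$ solves it with drift $E(x,t/T)/T$, provided that
$c^{m(p-1)-1}=1/T$.

\medskip
{\slshape Step 1.} Put $\kappa=m-\frac1{p-1}>1$. The hypothesis
$m(1-\alpha)>p'$ says exactly that we can choose $\beta$ with
\[
\frac1\kappa\Big(1+\frac\alpha{p-1}\Big)<\beta<1-\alpha .
\]
For a large integer $k_0$ let $M=2^{k_0}$, $n=2^{\lfloor\beta k_0\rfloor}$, and
\[
J=M^Nn,\qquad\rho=\frac1{4M},\qquad\tau=\frac1{4n},\qquad
\lambda=\frac1{J\rho^N}=\frac{4^N}{n}.
\]
We fix $k_0$ so large that
\begin{equation}\label{param}
\rho^{1-\alpha}<\tau,\qquad(\lambda^\kappa/\rho)^{p-1}<\rho^\alpha .
\end{equation}
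In particular $\rho<\tau$, $\lambda<1$ and $\lambda^\kappa<\rho$.

Choose $M^N$ disjoint closed cubes of side $2\rho$ in $[-\frac12,\frac12]^N$,
and $n$ disjoint closed intervals $I_1<\dots<I_n$ of length $\tau$ in $(0,1)$.
Their products are the closures of $J$ boxes $Q_j=\sigma_j(Q)$, where
\[
Q=\mathcal C\times[0,1),\qquad\sigma_j(x,t)=(z_j+\rho x,\ t_j+\tau t).
\]
Fix three drops $\phi_0,\phi_1,\phi_2$ of mass $1$ with disjoint supports in
$\mathcal C$. The drops $\phi_{i,j}(x)=\lambda\phi_i((x-z_j)/\rho)$ have mass
$1/J$, and $J$ is a power of $2$. We define $W^0,W^1,W^2$ and $\Psi$ on $Q$ by
applying Lemma \ref{lem2} on each component of $(0,1)\setminus\bigcup I_l$, as
follows.
\begin{itemize}
\item At $t=0$ there is only the drop $\phi_0$, of colour $0$. Before $I_1$ it
is split into $J$ drops of equal mass.
\item Before $I_l$, we place $M^N$ drops of colour $0$ at the positions
$\phi_{0,j}$, one for each box $Q_j$ with time interval $I_l$. All other drops
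are moved outside $[-\frac12,\frac12]^N$.
\item At the beginning of $I_l$ these $M^N$ drops are deleted. During $I_l$ the
others stay at rest and $\Psi=0$. At the end of $I_l$ we create, for each of
these boxes, the drops $\phi_{1,j}$ and $\phi_{2,j}$, of colours $1$ and $2$.
\item After $I_n$, the $J$ drops of colour $1$ are merged into $\phi_1$ and
those of colour $2$ into $\phi_2$.
\end{itemize}
The functions $W^i$ and $\Psi$ vanish in every box $Q_j$.

To remove the jumps in time, take a smooth $\eta\ge0$ with $\eta=1$ near $0$
and $\eta=0$ on $[\frac13,1]$, and put
\[
D^0=\eta(t)\phi_0,\qquad D^i=\eta(1-t)\phi_i\quad(i=1,2).
\]
For a word $\omega=j_1\cdots j_k$ of length $|\omega|=k\ge0$ let
$\sigma_\omega=\sigma_{j_1}\circ\dots\circ\sigma_{j_k}$ and
$Q_\omega=\sigma_\omega(Q)$. For a function $W$ on $Q$ let
$\mathcal S_\omega W=\lambda^kW\circ\sigma_\omega^{-1}$ in $Q_\omega$, and
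$\mathcal S_\omega W=0$ elsewhere. Then the functions
\[
\widehat W^i=W^i+\sum_j\mathcal S_jD^i,\qquad i=0,1,2,
\]
are nonnegative, of class $C^{1,1}$, and have disjoint supports. Moreover
$\widehat W^i-D^i$ has compact support in the interior of $Q$. When the colour
index is omitted, we mean the sum over the three colours.

\medskip
{\slshape Step 2.} Set $V^i_{-1}=D^i$ and, for $k\ge0$,
\[
V^i_k=\sum_{|\omega|\le k}\mathcal S_\omega W^i+\sum_{|\omega|=k+1}\mathcal S_\omega D^i .
\]
The functions $V_k^i$ and $V^i_{k-1}$ differ only in the boxes $Q_\omega$ with
$|\omega|=k$, where they equal $\mathcal S_\omega\widehat W^i$ and
$\mathcal S_\omega D^i$. Since $\lambda<1$, they converge uniformly to the
continuous function
\[
V^i=\sum_\omega\mathcal S_\omega W^i .
\]
The sets $\{V^i>0\}$, $i=0,1,2$, are pairwise disjoint.

For $W\ge0$ define the pressure and the associated velocity by
\[
\Pi[W]=\frac m\kappa W^\kappa,\qquad
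\mathbf q[W]=|\nabla\Pi[W]|^{p-2}\nabla\Pi[W].
\]
If $\Pi[W]$ is of class $C^1$, then so is $W^m$, and
\begin{equation}\label{press}
W\,\mathbf q[W]=|\nabla W^m|^{p-2}\nabla W^m .
\end{equation}
A nonnegative function $W$ with bounded second derivatives on $\R^{N+1}$
satisfies $|\nabla_{x,t}W|^2\le CW$. As $\kappa>1$, the pressure of such a
bounded function is of class $C^{1,1}$, and $\mathbf q[W]$ is H\"older
continuous with exponent $\min(1,p-1)\ge\alpha$. This applies to $D$,
$\widehat W$, $D^i$ and $\widehat W^i$, which are constant in time near $t=0$
and $t=1$.

We use the following observation. If $G\in C^\alpha$ has compact support in the
interior of $Q$, then the functions $G\circ\sigma_\omega^{-1}$ with
$|\omega|=k$ have disjoint supports. Since $\rho<\tau$, it follows that
\begin{equation}\label{hold}
\Big\|\sum_{|\omega|=k}G\circ\sigma_\omega^{-1}\Big\|_{C^\alpha(\R^N\times[0,1])}
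\le C\rho^{-\alpha k}\|G\|_{C^\alpha}.
\end{equation}
Now
\begin{align}
\Pi[V_k]-\Pi[V_{k-1}]
&=\lambda^{\kappa k}\sum_{|\omega|=k}\big(\Pi[\widehat W]-\Pi[D]\big)\circ\sigma_\omega^{-1},
\label{tel}\\
\mathbf q[V_k]-\mathbf q[V_{k-1}]
&=(\lambda^\kappa/\rho)^{(p-1)k}\sum_{|\omega|=k}
\big(\mathbf q[\widehat W]-\mathbf q[D]\big)\circ\sigma_\omega^{-1},\notag
\end{align}
and the same identities hold for each colour. By \eqref{param} and
\eqref{hold}, the pressures of $V$ and of each $V^i$ are of class $C^1$, and
$\mathbf q[V]\in C^\alpha$. Similarly, the first inequality in \eqref{param}
shows that
\[
\Psi_*=\sum_\omega(\rho^2/\tau)^{|\omega|}\,\Psi\circ\sigma_\omega^{-1}
\]
satisfies $\nabla\Psi_*\in C^\alpha$. We define
\[
E=\nabla\Psi_*+\mathbf q[V],\qquad u_i=V^0+V^i\quad(i=1,2).
\]
The field $E$ is compactly supported and of class $C^\alpha$. For $p=2$ it is
the gradient of $\Phi=\Psi_*+\Pi[V]$.

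\medskip
{\slshape Step 3.} Fix $i\in\{1,2\}$. On the open set $\{u_i>0\}$ we have
$V=u_i$. Hence \eqref{press} gives
\[
u_iE=u_i\nabla\Psi_*+|\nabla u_i^m|^{p-2}\nabla u_i^m .
\]
It remains to prove that
\begin{equation}\label{transport}
\partial_tu_i+\dv(u_i\nabla\Psi_*)=0 .
\end{equation}

Let $\varphi\in C^1_c(\R^N\times[0,1])$ and
$\mathcal L\varphi=\partial_t\varphi+\nabla\Psi_*\cdot\nabla\varphi$. Let
$\ell^0_\omega$ be the integral in $x$ of $\varphi\,\mathcal S_\omega D^0$ at
the initial time of $Q_\omega$. Let $\ell^i_\omega$ be the limit of the integral
of $\varphi\,\mathcal S_\omega D^i$ at its final time. Where
$\mathcal S_\omega W>0$, only the term of index $\omega$ contributes to
$\nabla\Psi_*$. Therefore \eqref{cont} and the construction in Step 1 give
\[
\int\mathcal S_\omega W^0\,\mathcal L\varphi=\sum_j\ell^0_{\omega j}-\ell^0_\omega,
\qquad
\int\mathcal S_\omega W^i\,\mathcal L\varphi=\ell^i_\omega-\sum_j\ell^i_{\omega j}.
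\]
Summing over $|\omega|<k$, we find
\[
\sum_{|\omega|<k}\int\mathcal S_\omega(W^0+W^i)\,\mathcal L\varphi
=\ell^i_\emptyset-\ell^0_\emptyset+\sum_{|\omega|=k}(\ell^0_\omega-\ell^i_\omega).
\]
For $|\omega|=k$, both $\ell^0_\omega$ and $\ell^i_\omega$ are integrals of
$\varphi$ against positive measures of mass $J^{-k}$ carried by
$\overline{Q_\omega}$, a set of diameter at most $C\tau^k$. There are $J^k$ such
words, so the last sum is $O(\tau^k)$. Letting $k\to\infty$ proves
\eqref{transport}.

Thus $u_1$ and $u_2$ solve \eqref{model}, with $u_i(0)=\phi_0$ and
$u_i(1)=\phi_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
We turn the time variable of the previous example into an angle. This gives two
stationary solutions, which then serve as barriers.

\medskip
{\slshape Step 1.} Apply the preceding construction with $p=2$ in dimension
$N-1\ge2$, and call the variables $(y,s)$. By \eqref{param}, \eqref{hold} and
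\eqref{tel}, the pressure $\Pi[V]$ is of class $C^{1,\alpha}$ jointly in
$(y,s)$. Near $s=0$ and $s=1$ the $V^i$ do not depend on $s$, and $\Psi_*=0$. We
extend the $V^i$ evenly and $\Psi_*$ oddly in $s$, with period $2$. By
\eqref{transport}, the field $\mathbf v=(\nabla_y\Psi_*,1)$ satisfies
\[
\dv_{y,s}\big((V^0+V^i)\mathbf v\big)=0
\quad\text{on }\mathcal C\times(\R/2\mathbb Z),\qquad i=1,2 .
\]
On the other hand $\dv_{y,s}(V^0\mathbf v)\ne0$, because $\int V^0dy$ equals $1$
at $s=0$ and $0$ at $s=1$.

The map
\[
(y,s)\mapsto\big(y_1,\dots,y_{N-2},\ \sqrt{2+y_{N-1}}\cos\pi s,\ \sqrt{2+y_{N-1}}\sin\pi s\big)
\]
embeds $\mathcal C\times(\R/2\mathbb Z)$ in $\R^N$ with constant Jacobian. We use
it to carry $V^i$ and $\mathbf v$ to $\R^N$, which preserves the two statements
above. We cut $\mathbf v$ off away from the support of $V$ and set
\[
E=\mathbf v+\nabla\Pi[V],\qquad\bar u_i=V^0+V^i,\qquad
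u_0=V^0=\min(\bar u_1,\bar u_2).
\]
Then $E\in C^\alpha(\R^N)$ has compact support. By \eqref{press}, $\bar u_1$ and
$\bar u_2$ are stationary solutions of \eqref{PME}, and $u_0$ is not.

\medskip
{\slshape Step 2.} For $i=1,2$ we construct a solution $u_i\le\bar u_i$ with
initial datum $u_0$. Let $B$ be an open ball containing the support of $V$. Put
$K_i(x,r)=\min(r^+,\bar u_i(x))E(x)$ and $w=|u|^{m-1}u$, and consider
\begin{equation}\label{trunc}
\partial_tu-\Delta w+\dv K_i(x,z)=0\ \text{ in }B\times(0,T),\qquad
w|_{\partial B}=0,\qquad u(0)=u_0 .
\end{equation}
Given $z\in L^2(B\times(0,T))$, the theory of \cite{Br} in $H^{-1}(B)$ provides
a unique solution with
\[
u\in C([0,T];L^{m+1}(B)),\qquad w\in L^2(0,T;H^1_0(B)),\qquad
\partial_tu\in L^2(0,T;H^{-1}(B)).
\]
The corresponding bounds are independent of $z$, since $K_i$ is bounded. By
monotonicity, the map $z\mapsto u$ is continuous from $L^2$ to $L^{m+1}$. Its
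range is relatively compact in $L^2$, by the usual estimates on translations in
space and time \cite{AL}. Schauder's theorem gives a solution of \eqref{trunc}
with $z=u$.

Subtract the equation of $\bar u_i$ from \eqref{trunc} and test with
$h_\eps(w-\bar u_i^m)$. On $\{u>\bar u_i\}$ the two convection terms coincide.
The chain rule therefore shows that
\[
t\mapsto\int_B\int_{\bar u_i(x)}^{u(x,t)}h_\eps\big(|r|^{m-1}r-\bar u_i^m(x)\big)\,dr\,dx
\]
is nonincreasing. It vanishes at $t=0$, so $u\le\bar u_i$. Testing with
$h_\eps(-w)$ gives $u\ge0$ in the same way, since $K_i=0$ on $\{u<0\}$. Hence
$K_i(x,u)=uE$ and $u$ has compact support in $B$. Extended by zero, it is a
bounded weak solution $u_i$ of \eqref{PME}, and its mass is constant.

\medskip
{\slshape Step 3.} Suppose that $u_1=u_2$ in $Q_T$. Then
$u_1(t)\le\min(\bar u_1,\bar u_2)=u_0$, and the two functions have the same
mass. So $u_1(t)=u_0$ for all $t$, which is impossible because $u_0$ is not a
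stationary solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
If $N\ge2$ and $\alpha<1-2/m$, then (a) fails by Theorem \ref{th2}, applied with
$p=2$ and an exponent between $\alpha$ and $1-2/m$. For the converse, let $u$
and $v$ be bounded weak solutions with the same initial datum. Note that $u$,
$u^m$ and $uE$ are integrable on $Q_T$, and likewise for $v$.

Suppose first that $\alpha\ge1-2/m$. Then (D) holds by Remark \ref{remD}, and
\eqref{kato} reads
\[
\partial_t(u-v)^+-\Delta(u^m-v^m)^++\dv\big((u-v)^+E\big)\le0 .
\]
Testing with $\zeta(x/R)$ and letting $R\to\infty$ gives $u\le v$. By symmetry,
$u=v$.

Suppose now that $N=1$ and that $E$ is bounded. We integrate the equation and
test near the maximum, a device used in \cite{Por} for equations with first
order terms. The function $Y(x,t)=\int_{-\infty}^x(u-v)(y,t)\,dy$ is continuous
and vanishes at $t=0$. Since the masses are conserved and
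$u,v\in C([0,T];L^1)$, it tends to $0$ as $|x|\to\infty$, uniformly in $t$. It
satisfies
\[
\partial_tY=\partial_x(u^m-v^m)-E\,(u-v)\quad\text{in }L^2_{\loc}(Q_T).
\]
Assume that $\sup Y>0$. Choose $\eps>0$ such that $\sigma=\max(Y-\eps t)>0$. For
$0<k<\sigma$, the function $Z=(Y-\eps t-k)^+$ has compact support and
$Z\le\sigma-k$. Multiply the equation by $Z$ and integrate over
$Q_t=\R\times(0,t)$. We use
\[
(u^m-v^m)(u-v)\ge|u-v|^{m+1},\qquad
\|E\|_\infty|u-v|\le\eps+C_\eps|u-v|^{m+1}.
\]
The terms $\eps\int_{Q_t}Z$ on the two sides cancel, and we obtain
\[
\frac12\int_\R Z(t)^2dx
+\big(1-C_\eps(\sigma-k)\big)\int_{Q_t\cap\{Z>0\}}|u-v|^{m+1}\le0 .
\]
For $k$ close to $\sigma$ this forces $Z=0$, a contradiction. Hence $Y\le0$. By
symmetry $Y=0$, that is, $u=v$.
\end{proof}

\end{document}
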